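\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{que}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\sB{\mathcal{B}}
\newcommand\sD{\mathcal{D}}
\newcommand\sE{\mathcal{E}}
\newcommand\sF{\mathcal{F}}
\newcommand\sL{\mathcal{L}}
\newcommand\sM{\mathcal{M}}
\newcommand\sO{\mathcal{O}}
\newcommand\sV{\mathcal{V}}
\newcommand\m{\mathfrak{m}}
\newcommand\ii{\mathrm{i}}
\newcommand\pH{{}^p\mathcal{H}}
\newcommand\ov{\overline}
\newcommand\wh{\widehat}
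\DeclareMathOperator{\Mel}{Mel}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rat}{rat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\IC}{IC}
\newcommand\hMel{\wh{\Mel}}

\title[A Torelli theorem for Alexander modules]{Alexander modules, Mellin inversion and a Torelli theorem for very affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The completed multivariable Alexander modules of a complex algebraic variety mapping to an affine torus carry mixed Hodge structures. We prove that a subvariety of a torus with finite stabilizer is determined, up to translation, by the real mixed Hodge structure on its middle Alexander module. We deduce that a smooth very affine variety of any dimension is determined up to isomorphism by the mixed Hodge structure on its rational homotopy type, with no lattice or polarization given. We also show that, away from objects of Euler characteristic zero, the Hodge-theoretic Mellin transformation is fully faithful on mixed Hodge modules. The main new ingredient is a rigidity theorem which compares the holomorphic and antiholomorphic Mellin integrals of a perverse sheaf.
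\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup}
The purpose of this paper is to find out how much of a complex algebraic variety is remembered by the Hodge theory of its Alexander modules.

Let $T=(\C^*)^n$, with coordinates $t_1,\dots,t_n$ and maximal compact subgroup $K=(S^1)^n$. Write $A=\Q[\pi_1(T,1)]=\Q[q_1^{\pm1},\dots,q_n^{\pm1}]$, let $\m\subset A$ be the augmentation ideal, and let $\sL_T$ be the tautological local system of $A$-modules. For a subfield $\Bbbk\subseteq\C$, the $\m$-adic completion of $A\otimes\Bbbk$ is $\Bbbk[[u]]$, where $u_j=\log q_j$. We identify the span of the $u_j$ with $H_1(T,\Bbbk)$.

The \emph{Mellin transform} of a perverse sheaf $P$ on $T$ is the $A$-module $\Mel(P)=H^0(T,P\otimes\sL_T)$. For a mixed Hodge module $\sM$ we write $\Mel(\sM)=\Mel(\rat\sM)$. Given a morphism $f\colon X\to T$, put $\sL_X=f^*\sL_T$. Elduque, Herrad\'on Cueto, Maxim and Wang \cite{EHMW} observed that the cohomological Alexander modules of $(X,f)$ are Mellin transforms of mixed Hodge modules:
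\begin{equation}\label{eq:alex}
H^i(X,\sL_X)=\Mel\big(H^if_*\Q_X^H\big).
\end{equation}
They used this to put a mixed Hodge structure (MHS) on the maximal Artinian submodule. We will work with the whole module, after completion. The quotient $\sL_k=\sL_T/\m^k\sL_T$ underlies a unipotent admissible variation of MHS, which is recalled in Section~\ref{sec:hodge}. Hence
\[
\Mel(\sM)/\m^k\Mel(\sM)=H^0(T,\sM\otimes\sL_k)
\]
carries a MHS for every $k$.

\begin{defn}
We denote by $\hMel(\sM)_\Bbbk$ the $\Bbbk[[u]]$-module $\varprojlim_k H^0(T,\sM\otimes\sL_k)\otimes\Bbbk$. For $\Bbbk=\C$ it has a Hodge filtration $F^\bullet$, the limit of the Hodge filtrations of the terms. For $\Bbbk=\Q$ or $\R$, a \emph{Hodge morphism over $\Bbbk$} is a $\Bbbk[[u]]$-linear map which is a morphism of $\Bbbk$-MHS modulo every power of $\m$. In the situation of \eqref{eq:alex} we write $\wh H^i(X,\sL_X)_\Bbbk$ and speak of the \emph{completed Alexander module}.
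\end{defn}

A perverse sheaf on $T$ is \emph{negligible} if its Euler characteristic is zero. When we speak of negligible sub-objects or quotients of a mixed Hodge module, we mean those of the underlying complex perverse sheaf. The \emph{stabilizer} of $Z\subseteq T$ is $\{x\in T\mid xZ=Z\}$. A variety is \emph{very affine} if it admits a closed embedding into an affine torus.

\subsection{Statement of results}
Our first result is a global Torelli theorem for Alexander modules.

\begin{theorem}\label{thm1}
Let $X$ be an irreducible variety of dimension $d$, and let $f\colon X\to T$ be birational onto its image. Assume that $Z=\ov{f(X)}$ has finite stabilizer and that $\pi_1(X_{\mathrm{reg}})\to\pi_1(T)$ is onto. Let $f'\colon X'\to T'$, $d'$ and $Z'$ satisfy the same assumptions. Suppose that $g\colon H_1(T,\R)\to H_1(T',\R)$ is a linear isomorphism, and that there is a $g$-semilinear isomorphism
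\[
\wh H^d(X,\sL_X)_\R\cong \wh H^{d'}(X',\sL_{X'})_\R
\]
which identifies the Hodge filtrations. Then:
\begin{enumerate}
\item $g$ is induced by an isomorphism of algebraic tori $T\cong T'$.
\item Under this isomorphism, $Z'=xZ$ for some $x\in K$.
\end{enumerate}
In particular, $X$ and $X'$ are birational, and they are isomorphic if $f$ and $f'$ are closed embeddings.
\end{theorem}

The assumption on fundamental groups is needed only for (1). It can be dropped if $T=T'$ and $g$ is the identity.

Completed Alexander modules can be computed from the rational homotopy type. For a smooth connected variety $X$, let $(E(X),F)$ be the algebra of $C^\infty$ logarithmic forms on a good compactification, with its Hodge filtration. It is a model for the complexification of Sullivan's algebra $A_{PL}(X,\Bbbk)$. We say that $X$ and $X'$ have the same \emph{Hodge homotopy type over $\Bbbk$} if there is an isomorphism $A_{PL}(X,\Bbbk)\simeq A_{PL}(X',\Bbbk)$ in the homotopy category of commutative differential graded algebras (cdgas) whose complexification is represented by a chain of filtered quasi-isomorphisms of cdgas between $(E(X),F)$ and $(E(X'),F)$. This holds whenever the mixed Hodge homotopy types of Morgan and Hain \cite{Mo78,Ha87b} are isomorphic. We do not need the weight filtration.

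\begin{theorem}\label{thm2}
Two smooth connected very affine varieties $X$ and $X'$ with the same Hodge homotopy type over $\Q$ are isomorphic. If $W_1H^1(X,\Q)=0$, it is enough that they have the same Hodge homotopy type over $\R$.
\end{theorem}

\begin{cor}\label{cor1}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Every smooth variety has a basis of Zariski open subsets which are determined, among smooth very affine varieties, by their Hodge homotopy types over $\Q$.
\item If the complements of two essential hyperplane arrangements have the same Hodge homotopy type over $\R$, then they are isomorphic.
\item A smooth connected very affine variety which has the same Hodge homotopy type over $\R$ as its own cohomology algebra is an affine torus.
\end{enumerate}
\end{cor}

The same method inverts the Mellin transformation on mixed Hodge modules. For $x\in T$, let $\sM_x$ be the direct image of $\sM$ under translation by $x$. There is a natural isomorphism $\epsilon_x\colon\hMel(\sM)_\C\to\hMel(\sM_x)_\C$, see \eqref{eq:eps}. It is a Hodge morphism over $\R$ if $x\in K$, and over $\Q$ if $x$ is a torsion point. If $\sM$ and $\sM'$ are pure of the same weight, then $\Hom(\rat\sM,\rat\sM')$ is a Hodge structure of weight zero. We write $\Hom_\Bbbk(\sM,\sM')$ for its space of $\Bbbk$-rational classes of type $(0,0)$. For $\Bbbk=\Q$, these are the morphisms of Hodge modules.

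\begin{theorem}\label{thm3}
Let $\sM$ and $\sM'$ be mixed Hodge modules on $T$ without nonzero negligible sub-objects or quotients.
\begin{enumerate}
\item The functor $\Mel$ identifies $\Hom_{\mathrm{MHM}(T)}(\sM,\sM')$ with the space of $A$-linear maps $\Mel(\sM)\to\Mel(\sM')$ whose completion is a Hodge morphism.
\item Suppose that $\sM$ and $\sM'$ are pure of the same weight. Put $K_\R=K$, and let $K_\Q$ be the torsion subgroup of $T$. For $\Bbbk=\Q$ or $\R$, the map $(h_x)\mapsto\sum_x\hMel(h_x)\circ\epsilon_x$ is an isomorphism
\[
\bigoplus_{x\in K_\Bbbk}\Hom_\Bbbk(\sM_x,\sM')\ \cong\ \big\{\text{Hodge morphisms }\hMel(\sM)_\Bbbk\to\hMel(\sM')_\Bbbk\big\}.
\]
\end{enumerate}
\end{theorem}

When $f$ has positive dimensional fibers, the Alexander modules therefore remember how the Hodge structures of the fibers vary.

\begin{cor}\label{cor2}
Let $f\colon X\to T$ and $f'\colon X'\to T$ be proper maps from smooth varieties. Suppose that there is a Hodge isomorphism $\wh H^i(X,\sL_X)_\Q\cong\wh H^i(X',\sL_{X'})_\Q$. Then every non-negligible simple summand of the Hodge module $H^if_*\Q^H_X$ is a torsion translate of a summand of $H^if'_*\Q^H_{X'}$.
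\end{cor}

\subsection{Sketch of our proof of Theorem \ref{thm1}}
Write $q_j=e^{-2\pi\ii s_j}$, and let $\F$ be the field of meromorphic functions of $s\in\C^n$. For a perverse sheaf $P$, the vector space $\Mel(P)\otimes_A\F$ has two natural $\C(s)$-structures. The first one, $D(P)$, is spanned by the Mellin integrals $\int t^s\omega$ of algebraic forms. The second one, $\ov D(P)$, is spanned by the antiholomorphic integrals $\int\bar t^{-s}\bar\omega$.

If $P$ underlies a mixed Hodge module, we show that the Hodge filtration on the completed Mellin transform spans $D(P)$. The real structure then gives $\ov D(P)$. What the completion forgets is the difference equation in $s$ satisfied by Mellin integrals, and this equation is what one needs in order to recover $P$.

The main step, Theorem~\ref{thm:rigid}, says that $D(Q)\cap\ov D(Q)=0$ for every simple perverse sheaf $Q$ other than a skyscraper at a point of $K$. In one variable this follows from Liouville's theorem, applied to the integral over one well chosen path. The general case is reduced to one variable by restricting $s$ to a very general line. We apply the result to the convolution of $P'$ with the dual of $P$, and find that the pair $(D,\ov D)$ determines a non-negligible simple perverse sheaf up to translation by $K$. Finally, the lattice of $T$ is recovered as the group of translations of $s$ which preserve the isomorphism class of this pair.

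\subsection{Comparison with earlier work}
Mixed Hodge structures were constructed on the torsion of one variable Alexander modules in \cite{EGHMW}, and on maximal Artinian submodules in \cite{EHMW}. Elduque and Herrad\'on Cueto \cite{EH24} constructed them on quotients of homological Alexander modules by powers of the augmentation ideal, for smooth varieties mapping to semiabelian varieties. The existence of a MHS on such quotients is therefore not a new point of this paper, and we do not use any comparison with their construction. The Artinian submodule in \cite{EHMW} comes from a local system on $T$, which is negligible, and it is governed by the theorem of Hain and Zucker \cite{HZ87}. Theorem~\ref{thm3} is a counterpart of the full faithfulness in \cite{HZ87} for objects which are not negligible.

Torelli theorems for the integral MHS on the fundamental group of a curve go back to Hain and Pulte \cite{Ha87a,Pu88}. Kawahara \cite{Ka02} related the MHS on the fundamental group of an arrangement complement to cross ratios. Carlson, Clemens and Morgan \cite{CCM81} gave examples in which the MHS on $\pi_3$ sees more than cohomology. Topaz \cite{To17} recovers a function field of dimension at least two from the MHS and cup product on the limit of $H^1$ over \emph{all} its models, whereas Theorem~\ref{thm2} uses a single variety. Corollary~\ref{cor1}(a) is a Hodge-theoretic analogue of a theorem of Schmidt and Stix \cite{SS16} on \'etale homotopy types. A different analogue of anabelian geometry, based on Higgs bundles and applying to curves and ball quotients, is given in \cite{Wa26}. Corollary~\ref{cor1}(c) implies that tori are the only smooth very affine varieties which are mixed Hodge formal in the sense of Magalh\~aes \cite{Ma26}. We are not aware of an earlier Torelli theorem covering very affine varieties of arbitrary dimension.

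Several of our tools are borrowed. The difference module $D(P)$ and its solution by period integrals are due to Aomoto \cite{Ao75} and to Loeser and Sabbah \cite{LS91}. Once $D(P)$ has been identified with the span of the Hodge filtration, Theorem~\ref{thm3}(1) is a short consequence of their point of view. The convolution formalism is that of Gabber and Loeser \cite{GL96}. Comparing holomorphic with antiholomorphic integrals is the idea behind single-valued periods. For punctured projective lines, the relation of these to unipotent Hodge theory is studied by Brown and Dupont \cite{BD23}.

Our proofs use the whole completion and are not effective. This leaves the following problem.

\begin{que}
Is there an integer $k$, depending only on $n$ and on the degrees of $Z$ and $Z'$, such that Theorem~\ref{thm1} holds with the Alexander modules taken modulo $\m^k$?
\end{que}

\subsection{Structure of the paper}
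Section~\ref{sec:mellin} recalls the Mellin transformation and its period map. Section~\ref{sec:hodge} expresses the Hodge filtration in terms of periods. The rigidity theorem is proved in Section~\ref{sec:rigid}, which does not use Hodge theory. Theorems~\ref{thm1} and~\ref{thm3} and Corollary~\ref{cor2} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm2} and Corollary~\ref{cor1} in Section~\ref{sec:homotopy}. Section~\ref{sec:ex} contains examples.

We use the standard theory of regular holonomic $\sD$-modules \cite{HTT} and of algebraic mixed Hodge modules \cite{Sa90}. \emph{Very general} means outside a countable union of proper closed analytic subsets.

\section{Mellin transformation and periods}\label{sec:mellin}

In this section and in Section~\ref{sec:rigid}, perverse sheaves have complex coefficients, and we write $A$ for $A\otimes\C$. Let $\delta_x$ be the rank one skyscraper at $x\in T$. The convolution of two perverse sheaves is $P*P'=\pH^0R\mu_*(P\boxtimes P')$, where $\mu$ is the multiplication of $T$. Thus $P_x=\delta_x*P$ is the translate of $P$ by $x$.

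\begin{theorem}[Gabber--Loeser]\label{thm:GL}\leavevmode
\begin{enumerate}
\item For every constructible complex $\sF$ on $T$, we have $H^i(T,\sF\otimes\sL_T)=\Mel(\pH^i\sF)$. The functor $\Mel$ is exact, and $\Mel(P)$ is finitely generated of rank $\chi(T,P)$.
\item The negligible perverse sheaves form a Serre subcategory. Convolution makes the quotient a Tannakian category with unit $\delta_1$.
\item The support of a negligible simple perverse sheaf has a stabilizer of positive dimension.
\end{enumerate}
\end{theorem}

These are \cite[Theorems 3.4.1, 3.7.5 and 5.1.1]{GL96}, see also \cite{Kr14} for (2). They are stated there for $\ell$-adic sheaves. They apply here because finitely many complex perverse sheaves are defined over a finitely generated ring, and hence become $\ell$-adic under a suitable isomorphism $\C\cong\ov\Q_\ell$. Proofs of (1) and (3) in the analytic topology are in \cite{LMW18,LMW21}.

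Put $q_j=e^{-2\pi\ii s_j}$, so that $u_j=-2\pi\ii s_j$. Let $\sO$ be the sheaf of holomorphic functions of $s\in\C^n$, and let $\F$ be the field of meromorphic functions on $\C^n$. We orient the generators $q_j$ so that $\sL_T\otimes_A\sO$ is the sheaf $\sO\cdot t^{-s}$ of flat sections of
\begin{equation}\label{eq:conn}
d+\sum_j s_j\,\frac{dt_j}{t_j}.
\end{equation}
Its specialization at $s=a$ is a rank one local system $L_a$, which is trivial exactly when $a\in\Z^n$.

Let $P$ be a perverse sheaf. We write
\[
V=\Mel(P),\qquad \sV=V\otimes_A\sO,\qquad V_\F(P)=V\otimes_A\F.
\]
Let $M$ be the regular holonomic algebraic $\sD_T$-module with $\DR(M)=P$, identified with its space of global sections. Twisted by \eqref{eq:conn}, the algebraic de Rham complex of $M[s]$ is the Koszul complex of the operators $\theta_j+s_j$, where $\theta_j=t_j\partial/\partial t_j$. We place it in degrees $[-n,0]$. Its only cohomology is $M$, in degree zero, with $s_j$ acting as $-\theta_j$. We always regard $M$ as a $\C[s]$-module in this way. It is countably generated, and $t^ab(s)=b(s+a)t^a$ for $a\in\Z^n$ and $b\in\C[s]$.

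On $T\times\C^n$, the corresponding relative analytic de Rham complex is quasi-isomorphic to $P\otimes\sL_T\otimes_A\sO$. Indeed, locally on $T$ the twist is removed by the factor $t^{-s}$, and then this is the K\"unneth formula with one holonomic factor \cite[\S4.7]{HTT}. Since $P$ is algebraically constructible, the direct image of this complex on $\C^n$ is $\sV$. For $m\in M$, the top degree form $m\,\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_n}{t_n}$ is a cocycle. Taking its class defines the \emph{period map} (cf.\ \cite{LS91})
\[
\per\colon M\longrightarrow\Gamma(\C^n,\sV)=V\otimes_A\sO(\C^n).
\]
It is natural in $P$ and $\C[s]$-linear, and
\begin{equation}\label{eq:shift}
\per(t^am)(s)=\per(m)(s+a)\qquad(a\in\Z^n).
\end{equation}
Here the shift acts on the factor $\sO(\C^n)$, which makes sense because it fixes $A$.

Let $\m_a\subset\C[s]$ be the maximal ideal of $a\in\C^n$. By construction, the induced map
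\begin{equation}\label{eq:comp}
M/\m_a^kM\longrightarrow\sV/\m_a^k\sV
\end{equation}
is the comparison map between the top algebraic de Rham cohomology and the top Betti cohomology of the regular holonomic module $M[s]/\m_a^k$, twisted by \eqref{eq:conn}. It is therefore an isomorphism. A section of $\sV$ is determined by its jets, so $\per$ inherits the following compatibilities from the comparison isomorphism. They hold up to nonzero constant factors, which will play no role.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P:twist} The sheaf $\sV$ and the period map of $P\otimes L_a$ are the pullbacks of those of $P$ under $s\mapsto s+a$.
\item\label{P:conv} The $\sD$-module of $P*P'$ is $M\otimes_{\C[s]}M'$, its Mellin transform is $V\otimes_AV'$, and $\per(m\otimes m')=\per(m)\otimes\per(m')$.
\item\label{P:slice} Write $s=(s_1,s')$, let $c\in\C^{n-1}$, and let $P^c=\pH^0R(t_1)_*(P\otimes L_{(0,c)})$, a perverse sheaf on $\C^*$. Its $\sD$-module is $M^c=M/(s'-c)M$. Its sheaf $\sV$ and its period map are obtained from those of $P$ by restriction to the line $s'=c$.
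\end{enumerate}

\begin{lemma}\label{lem:form}\leavevmode
\begin{enumerate}
\item The period map induces an isomorphism $M\otimes_{\C[s]}\F\cong V_\F(P)$. In particular, $P$ is negligible if and only if $M$ is a torsion $\C[s]$-module.
\item If $P$ has no nonzero negligible sub-object, then $M$ is torsion free over $\C[s]$ and $V$ is torsion free over $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose elements of $M$ which form a basis of $M\otimes\C(s)$. Since $M$ is countably generated, they form a basis of $M$ after countably many nonzero polynomials are inverted. Hence they form a basis of $M/\m_aM$ for very general $a$. By \eqref{eq:comp}, their periods form a basis of a very general fiber of $\sV$, and therefore of $V_\F(P)$.

(2) The $\C[s]$-torsion of $M$ is a $\sD_T$-submodule, so it vanishes by (1). Suppose that $V$ has an associated prime of height $e\geq1$. By the Auslander--Buchsbaum formula, the group
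\[
\Tor_e^A(V,\C_a)=H^{-e}(T,P\otimes L_a)=\Tor_e^{\C[s]}(M,\C_a)
\]
is nonzero for all $a$ in an analytic subset of codimension $e$. Here $\C_a$ is the residue field at $a$. On the other hand, $M$ is a countable increasing union of finitely generated torsion free modules. For each of them, the same formula shows that $\Tor_e(-,\C_a)$ vanishes outside a subvariety of codimension at least $e+1$. This is a contradiction.
\end{proof}

\begin{defn}
We denote by $D(P)\subset V_\F(P)$ the $\C(s)$-span of $\per(M)$.
\end{defn}

By Lemma~\ref{lem:form}, $D(P)\cong M\otimes\C(s)$ is a $\C(s)$-structure on $V_\F(P)$. By \eqref{eq:shift}, it is stable under shifts by $\Z^n$.

We also record the effect of translations. A choice of $\log x$ gives, by parallel transport in $\sL_T$, an $A$-linear isomorphism $\iota_x\colon\Mel(P)\to\Mel(P_x)$. It is defined over $\Q$ if $P$ is. Set
\begin{equation}\label{eq:eps}
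\epsilon_x=x^s\iota_x,\qquad x^s=\exp\Big(-\sum_ju_j\frac{\log x_j}{2\pi\ii}\Big).
\end{equation}
This is the isomorphism induced by the translation invariance of the connection \eqref{eq:conn} on the trivial bundle. So it does not depend on $\log x$, it commutes with the period maps, and $\epsilon_x\epsilon_y=\epsilon_{xy}$. As a power series in $u$, the factor $x^s$ is real if and only if $x\in K$, and rational if and only if $x$ is a torsion point.

\section{The Hodge filtration}\label{sec:hodge}

The flat bundle of $\sL_k$ is $\sO_T[s]/(s)^k$ with the connection \eqref{eq:conn}. Let $W_{-2j}=\m^j\sL_k$, and let $F^{-j}$ consist of the polynomials in $s$ of degree at most $j$. This is the standard unipotent admissible variation on $\sL_k$ \cite{HZ87}, often called the logarithmic variation. Its graded pieces are sums of copies of $\Q(j)$, and multiplication by each $u_i$ is a morphism $\sL_k\to\sL_k(-1)$. Both filtrations are translation invariant, so $\epsilon_x$ preserves the Hodge and weight filtrations for every $x\in T$.

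Let $\sM$ be a mixed Hodge module on $T$, with complex perverse sheaf $P$ and filtered $\sD$-module $(M,F_\bullet)$. Put
\[
\wh V=\hMel(\sM)_\C,\qquad N(\sM)=\bigcup_pF^p\wh V.
\]
Recall that Deligne's bigrading $I^{p,q}$ of a MHS splits $F$ and $W$, is functorial, and is compatible with tensor products.

\begin{prop}\label{prop:F}\leavevmode
\begin{enumerate}
\item $N(\sM)=\bigoplus_{p,q}I^{p,q}$ is a finitely generated bigraded $\C[s]$-module, with $s_j$ of bidegree $(-1,-1)$. It generates $\wh V$ over $\C[[s]]$.
\item Every element of $N(\sM)$ is the Taylor expansion at $s=0$ of $\per(m)$, for some $m\in M$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The MHS $\m^k\wh V/\m^{k+1}\wh V$ is a quotient of a sum of copies of $(\wh V/\m\wh V)(k)$. So for fixed $p$ and $q$, the subspaces $F^p$ and $I^{p,q}$ of $\wh V/\m^k\wh V$ are independent of $k\gg0$. This gives the bigrading. Lift a bihomogeneous basis of $\wh V/\m\wh V$ to bihomogeneous elements of $N(\sM)$. Their multiples by monomials span every $\wh V/\m^k\wh V$, hence every $I^{p,q}$.

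(2) Let $j\colon T\hookrightarrow\ov T=(\mathbb P^1)^n$. The filtered $\sD$-module of $\sM\otimes\sL_k$ is $M[s]/(s)^k$, twisted by \eqref{eq:conn}, with
\begin{equation}\label{eq:tensorF}
F_p=\sum_\alpha F_{p-|\alpha|}M\cdot s^\alpha .
\end{equation}
Since $j$ is affine, $j_*$ is exact on mixed Hodge modules, and it is the sheaf-theoretic direct image on $\sD$-modules. The kernel of $j_*(\sM\otimes\sL_{k+1})\to j_*(\sM\otimes\sL_k)$ is a sum of copies of $j_*\sM(k)$, on which $F_p$ vanishes for $k\gg0$. Morphisms of mixed Hodge modules are strict. Hence $F_pj_*(\sM\otimes\sL_k)$ is independent of $k\gg0$, and in the limit it defines a coherent subsheaf $\sF_p\subset(j_*M)[[s]]$.

By \eqref{eq:tensorF}, the coefficient of $s^\alpha$ in a section of $\sF_p$ vanishes on $T$ once $|\alpha|$ exceeds a bound depending only on $p$. As $j_*M$ has no sections supported on the boundary, we get $\sF_p\subset(j_*M)[s]$. Therefore
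\[
C_p=\big[\sF_p\to\Omega^1_{\ov T}\otimes\sF_{p+1}\to\dots\to\Omega^n_{\ov T}\otimes\sF_{p+n}\big]
\]
is a subcomplex of the twisted algebraic de Rham complex of $(j_*M)[s]$. The hypercohomology of the latter complex is $M$.

For $k\gg0$, the complex $C_p$ maps isomorphically onto $F_p\DR j_*(\sM\otimes\sL_k)$. By the definition of the direct image of a mixed Hodge module, $F^{-p}H^0(T,\sM\otimes\sL_k)$ is thus the image of the composition
\[
H^0(\ov T,C_p)\longrightarrow M\longrightarrow M/(s)^kM\overset{\eqref{eq:comp}}{\cong}\wh V/\m^k\wh V .
\]
The first space is finite dimensional, and the first map does not depend on $k$. Passing to the limit, $F^{-p}\wh V$ lies in the image of $M$.
\end{proof}

Taylor expansion embeds $\F$ into the fraction field $\wh\F$ of $\C[[s]]$.

\begin{cor}\label{cor:span}
In $\wh V\otimes_{\C[[s]]}\wh\F=V_\F(P)\otimes_\F\wh\F$, the $\C(s)$-span of the image of $N(\sM)$ is $D(P)$.
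\end{cor}

\begin{proof}
The span is contained in $D(P)$ by Proposition~\ref{prop:F}(2), and it has full dimension by Proposition~\ref{prop:F}(1).
\end{proof}

\section{Holomorphic and antiholomorphic periods}\label{sec:rigid}

For $\varphi\in\F$, put $\varphi^*(s)=\ov{\varphi(-\bar s)}$. This antilinear involution fixes $q_j$ and $u_j$, and preserves $\C(s)$. Let $\ov P$ be the perverse sheaf obtained from $P$ by conjugating the coefficients. We have an antilinear bijection
\[
V_\F(\ov P)\to V_\F(P),\qquad (v\otimes\varphi)^*=\bar v\otimes\varphi^* .
\]

\begin{defn}
We set $\ov D(P)=D(\ov P)^*$ and $B(P)=\big(V_\F(P),D(P),\ov D(P)\big)$.
\end{defn}

Let $\sB$ be the category of finite dimensional $\F$-vector spaces with two $\C(s)$-structures, the morphisms being the linear maps which preserve both. It is an abelian category whose objects have finite length. The functor $B$ takes values in $\sB$, is exact, and kills exactly the negligible objects. Both $D(P)$ and $\ov D(P)$ are stable under shifts by $\Z^n$.

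For example, in the basis $\iota_x(1)$ of $\Mel(\delta_x)$ we have $D(\delta_x)=\C(s)x^s$ and $\ov D(\delta_x)=\C(s)\bar x^{-s}$. These lines coincide if $x\in K$. Otherwise they are distinct, since the ratio $\prod_j|x_j|^{2s_j}$ is not a rational function.

\begin{theorem}\label{thm:rigid}
Let $P$ be a simple perverse sheaf on $T$. If $D(P)\cap\ov D(P)\neq0$, then $P\cong\delta_x$ for some $x\in K$.
\end{theorem}

We start with the case of one variable.

\begin{prop}\label{prop:one}
Let $Q$ be a perverse sheaf on $\C^*$ with $D(Q)\cap\ov D(Q)\neq0$. Then $Q$ has a simple sub-object which is either negligible or a skyscraper.
\end{prop}

\begin{proof}
Assume the contrary. By Lemma~\ref{lem:form}, the period map embeds the $\sD$-module $M$ of $Q$ into $D(Q)$. Then $M\cap\ov D(Q)$ is a nonzero $\sD$-submodule of $M$. Choose a simple submodule of it, and let $Q_0\subseteq Q$ be the corresponding perverse sheaf. Since $\ov D(Q)\cap V_\F(Q_0)=\ov D(Q_0)$, we may replace $Q$ by $Q_0$.

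So $Q$ is the intermediate extension of $L[1]$, where $L$ is an irreducible local system on $U=\C^*\setminus\Sigma$, and $L$ has nontrivial local monodromy at each point of the finite set $\Sigma$. This set is nonempty, because local systems on $\C^*$ are negligible. After replacing $t$ by $1/t$ if necessary, a point $x\in\Sigma$ of smallest modulus satisfies $|x|\leq1$. Write $x=re^{\ii\vartheta}$. The open segment from $0$ to $x$ lies in $U$.

Let $M'$ be the $\sD$-module of $\ov Q$. Clearing denominators, we find $0\neq m\in M$ and $m'\in M'$ such that
\begin{equation}\label{eq:mm}
\per(m)=\per(m')^*\quad\text{in }V_\F(Q).
\end{equation}
By \eqref{eq:shift}, this relation is preserved when $(m,m')$ is replaced by $(p(t)m,\ \bar p(1/t)m')$, where $p$ is a nonzero polynomial and $\bar p$ has the conjugate coefficients. Take $p=(t-x)^\nu(t-1/\bar x)^\nu$ with $\nu\gg0$. Both $p(t)$ and $\bar p(1/t)$ vanish to order at least $\nu$ at $x$. Since the singularities are regular, we may thus assume that the coordinates of $m$ and $m'$ in flat frames are bounded on sectors at $x$.

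\emph{A period integral.} Choose a flat section $\lambda_0$ of the dual local system $L^\vee$ along the segment such that $\lambda=(1-T_x)\lambda_0\neq0$, where $T_x$ is the local monodromy at $x$. Let $T_0$ be the monodromy of $L^\vee\otimes\sL_T^\vee$ around $0$. The operator $T_0-1$ is invertible over the fraction field of $A$. We form a twisted cycle in $U$ from three pieces: a small circle around $0$ with coefficient $(T_0-1)^{-1}\lambda$, a small circle around $x$ with coefficient $\lambda_0$, and the part of the segment between them with coefficient $\lambda$. Restriction to $U$, followed by evaluation on this cycle, defines a linear form $\gamma\colon V_\F(Q)\to\F$.

The value $\gamma(\per(m))$ is the integral of $t^sm\,dt/t$ over the cycle, and it does not depend on the radii of the circles. For $\operatorname{Re}s\gg0$, the contributions of both circles tend to zero with their radii. Hence the meromorphic function $J(s)=e^{-\ii\vartheta s}\gamma(\per(m))$ satisfies
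\begin{equation}\label{eq:right}
J(s)=\int_0^r\rho^{s}a(\rho)\,\frac{d\rho}{\rho}\qquad(\operatorname{Re}s\gg0),\qquad a(\rho)=\langle\lambda,m\rangle(\rho e^{\ii\vartheta}).
\end{equation}
The same formula holds for $m'$ and the cycle with conjugate coefficients. Apply $*$ to that formula, and note that $(e^{\ii\vartheta s})^*=e^{\ii\vartheta s}$. By \eqref{eq:mm}, we get
\begin{equation}\label{eq:left}
J(s)=\int_0^r\rho^{-s}b(\rho)\,\frac{d\rho}{\rho}\qquad(\operatorname{Re}s\ll0),\qquad b(\rho)=\ov{\langle\bar\lambda,m'\rangle(\rho e^{\ii\vartheta})}.
\end{equation}

\emph{The function $J$ is rational.} Since $r\leq1$, we can extend $a$ and $b$ by zero to $(0,1)$. Call a function \emph{elementary} if it is a finite linear combination of functions $\rho^\alpha(\log\rho)^k$, with $\alpha\in\C$ and $k\geq0$. We have
\begin{equation}\label{eq:elem}
\int_0^1\rho^{s+\alpha}(\log\rho)^k\,\frac{d\rho}{\rho}=\frac{(-1)^kk!}{(s+\alpha)^{k+1}}.
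\end{equation}
By regularity at $0$, we can write $a=a_0+a_1$, with $a_0$ elementary and $|a_1(\rho)|\leq C\rho$ on $(0,1)$. By \eqref{eq:right} and analytic continuation, on the half plane $\operatorname{Re}s\geq0$ the function $J$ is the sum of a rational function vanishing at infinity and a bounded function. By \eqref{eq:left}, the same is true on $\operatorname{Re}s\leq0$. So $J$ is meromorphic on $\C$ and bounded outside a disc. It is therefore rational.

\emph{Conclusion.} By \eqref{eq:right}, $J$ tends to zero as $s\to+\infty$. Its partial fraction expansion, \eqref{eq:elem} and the injectivity of the Laplace transform show that $a$ is elementary on $(0,r)$. Hence there is a nonzero polynomial $\beta$ with $\langle\lambda,\beta(\theta)m\rangle=0$ along the segment. The analytic continuations of $\lambda$ span $L^\vee$, because $L$ is irreducible. So $\beta(\theta)m$ vanishes on $U$, and hence in the simple module $M$. This contradicts the fact that $M$ is torsion free over $\C[s]$.
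\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By the computation for $\delta_x$ above, it suffices to show that the support of $P$ is a point. Suppose that one of the coordinates, say $t_1$, is not constant on the support. We use the notation of \ref{P:slice}, and show that for very general $c\in\C^{n-1}$ the perverse sheaf $P^c$ contradicts Proposition~\ref{prop:one}.

First, $D(P^c)\cap\ov D(P^c)\neq0$. Indeed, choose $m$ and $m'$ with $\per(m)=\per(m')^*\neq0$ in $V_\F(P)$. Outside a proper analytic subset of $\C^n$, the sheaf $\sV$ is locally free, and these two sections agree and do not vanish. For very general $c$, the line $s'=c$ is not contained in this subset. The conjugate of $P^c$ is $(\ov P)^{-\bar c}$. So by \ref{P:slice}, the common restriction of the two sections to the line lies in both $D(P^c)$ and $\ov D(P^c)$.

Second, $P^c$ has no nonzero negligible sub-object. Since $P$ is simple and not negligible, $M$ is a countable increasing union of finitely generated torsion free $\C[s]$-modules. Each of them is locally free outside a subvariety of codimension at least two, and a very general line $s'=c$ avoids all these subvarieties. So $M^c$ is a direct limit of free $\C[s_1]$-modules. Hence it is torsion free, and Lemma~\ref{lem:form}(1) applies.

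Third, $P^c$ has no skyscraper sub-object. There is a finite set $\Sigma\subset\C^*$ outside which $t_1$ is a locally trivial fibration, compatibly with a stratification adapted to $P$ \cite[\S5]{Ve76}. Then $P^c$ is a shifted local system outside $\Sigma$, for every $c$. Let $y\in\Sigma$. Multiplication by $t_1-y$ is injective on $M$, because $M$ is simple and is not supported on $\{t_1=y\}$. The kernel of $t_1-y$ on $M^c$ is therefore a quotient of
\[
\Tor_1^{\C[s']}\big(M/(t_1-y)M,\ \C_c\big).
\]
A countably generated $\C[s']$-module becomes free after countably many nonzero polynomials are inverted. So this group vanishes for very general $c$, and $\delta_y$ is not a sub-object of $P^c$.
\end{proof}

We now use convolution to pass from elements to morphisms.

\begin{cor}\label{cor:hom}
Let $P$ and $P'$ be semisimple perverse sheaves without nonzero negligible summands. Then $B(P)$ is semisimple, and $h\mapsto\Mel(h)\circ\epsilon_x$ induces an isomorphism
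\[
\bigoplus_{x\in K}\Hom(P_x,P')\otimes_\C\C(s)\ \cong\ \Hom_\sB\big(B(P),B(P')\big).
\]
\end{cor}

\begin{proof}
For the first assertion, we may assume that $P$ is simple. Shifts by $\Z^n$ permute the sub-objects of $B(P)$, so they preserve its socle. The preimage of the socle under $\per$ is thus a nonzero $\sD_T$-submodule of $M$, and hence is all of $M$.

Let $P^\vee$ be the dual of $P$ in the Tannakian category of Theorem~\ref{thm:GL}(2). By the K\"unneth formula, $V_\F$ is a tensor functor on this category. So the evaluation $P^\vee*P\to\delta_1$ identifies $V_\F(P^\vee)$ with the dual of $V_\F(P)$. By \ref{P:conv} and the naturality of $\per$, it identifies $D(P^\vee)$ with the dual of $D(P)$, and likewise for $\ov D$. Setting $Q=P^\vee*P'$, we obtain
\[
\Hom_\sB\big(B(P),B(P')\big)=D(Q)\cap\ov D(Q).
\]
In a Tannakian category of characteristic zero, tensor products of semisimple objects are semisimple. So in the quotient category $Q$ is a direct sum of simple perverse sheaves. By Theorem~\ref{thm:rigid}, only the summands $\delta_x$ with $x\in K$ contribute to the intersection, and each of them contributes the line $\C(s)\,x^s\iota_x(1)$. Finally, $\Hom(\delta_x,Q)=\Hom(P_x,P')$ by duality. Under our assumptions on $P$ and $P'$, the last space is the same in the quotient category as in the category of perverse sheaves.
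\end{proof}

\begin{cor}\label{cor:factors}
Let $P$ and $P'$ be arbitrary perverse sheaves with $B(P)\cong B(P')$. Then every non-negligible composition factor of $P$ is the translate, by a point of $K$, of a composition factor of $P'$.
\end{cor}

\begin{proof}
Let $Q$ be such a factor. By the Jordan--H\"older theorem in $\sB$, there is a composition factor $Q'$ of $P'$ such that $B(Q)$ and $B(Q')$ have a composition factor in common. Both objects are semisimple, so there is a nonzero morphism between them. Now apply Corollary~\ref{cor:hom}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

The following lemma connects the two previous sections.

\begin{lemma}\label{lem:bridge}
Let $\sM$ and $\sM'$ be mixed Hodge modules on $T$, with complex perverse sheaves $P$ and $P'$. An $\R[[u]]$-linear map $\phi\colon\hMel(\sM)_\R\to\hMel(\sM')_\R$ which preserves the Hodge filtrations induces a morphism $B(P)\to B(P')$. The same holds for two tori and a $g$-semilinear map, after the variables are identified by means of $g$.
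\end{lemma}

\begin{proof}
By Corollary~\ref{cor:span}, the extension of $\phi$ to $\wh\F$ maps $D(P)$ to $D(P')$. Hence it maps $V_\F(P)$ to $V_\F(P')$. Since $P$ is defined over $\Q$ and $u_j^*=u_j$, the involution $*$ extends the complex conjugation of $\wh V$. So $\phi$ commutes with $*$, and it maps $\ov D(P)$ to $\ov D(P')$. A real linear change of the variables $u_j$ preserves $\C(s)$, $\F$ and $*$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $P=\pH^dRf_*\C_X$. The map $f$ is an isomorphism over a smooth dense open subset of $Z$. So $\IC_Z$ is a composition factor of $P$, and all the other factors have supports of dimension less than $d$. By Theorem~\ref{thm:GL}(3), $\IC_Z$ is not negligible. The same applies to $P'=\pH^{d'}Rf'_*\C_{X'}$.

Use $g$ to identify the two spaces of variables $s$. We get a single space $\C^n$ with two lattices $\Lambda=\Z^n$ and $\Lambda'$, which correspond to $H^1(T,\Z)$ and $H^1(T',\Z)$. By Lemma~\ref{lem:bridge}, $B(P)\cong B(P')$.

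For $a\in\C^n$, the substitution $s\mapsto s+a$ is an automorphism of $\F$ which preserves $\C(s)$. It therefore defines an autoequivalence $\tau_a$ of $\sB$. The conjugate of $L_a$ is $L_{-\bar a}$. So \ref{P:twist}, applied to $P$ and to $\ov P$, gives $\tau_aB(P)\cong B(P\otimes L_a)$. The same formula on $T'$ gives $\tau_aB(P')\cong B(P')$ for $a\in\Lambda'$. For such $a$, we conclude that
\[
B(P\otimes L_a)\cong\tau_aB(P)\cong\tau_aB(P')\cong B(P')\cong B(P).
\]
By Corollary~\ref{cor:factors}, $\IC_Z\otimes L_a$ is a translate of a composition factor of $P$. Its support has dimension $d$, so it is a translate of $\IC_Z$. Hence $L_a$ is trivial on a dense open subset of $Z$, and $f^*L_a$ is trivial on $X_{\mathrm{reg}}$. By the assumption on fundamental groups, $L_a$ is trivial, that is, $a\in\Lambda$. Thus $\Lambda'\subseteq\Lambda$, and equality holds by symmetry. This proves (1).

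We may now identify $T$ with $T'$. By Corollary~\ref{cor:factors}, there is $x\in K$ such that $\IC_{xZ}$ is a composition factor of $P'$. In particular $d\leq d'$, and $d=d'$ by symmetry. This factor must then be $\IC_{Z'}$, so $Z'=xZ$.
\end{proof}

For the next proof, recall that $H=\Hom(\rat\sM,\rat\sM')$ carries a MHS, since it is the lowest cohomology group of the internal Hom of $\sM$ and $\sM'$. By adjunction \cite[\S2]{Sa90b}, the evaluation $H\otimes\sM\to\sM'$ is a morphism of mixed Hodge modules, and $\Hom_{\mathrm{MHM}(T)}(\sM,\sM')=H\cap W_0\cap F^0$. Consequently:
\begin{equation}\label{eq:bideg}
\text{an element of }I^{p,q}(H)\text{ induces a map }N(\sM)\to N(\sM')\text{ of bidegree }(p,q).
\end{equation}
If $\sM$ and $\sM'$ are pure of the same weight, then their perverse sheaves are semisimple, and $H$ is pure of weight zero by the theorem of the fixed part.

\begin{proof}[Proof of Theorem \ref{thm3}]
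Let $P$, $P'$ be the complex perverse sheaves and $M$, $M'$ the $\sD$-modules. By Lemma~\ref{lem:form}(2), the Mellin transforms are torsion free, and hence so are their completions. A map between them is therefore determined by its extension to $\wh\F$. For $0\neq h\in H_\C$, the extension of $\Mel(h)$ is nonzero, because the image of $h$ is not negligible.

(1) Let $\phi$ be an $A$-linear map whose completion is a Hodge morphism. By Lemma~\ref{lem:bridge}, it maps $D(P)$ to $D(P')$. Being defined over $A$, it commutes with shifts. By \eqref{eq:shift}, it gives a $\sD_T$-linear map $M\to M'\otimes\C(s)$. The image of $M$ in $(M'\otimes\C(s))/M'$ is a torsion $\C[s]$-module. It is thus a negligible quotient of $M$, so it vanishes. We obtain a morphism $M\to M'$, that is, a unique $h\in H_\C$ with $\Mel(h)=\phi$.

Since $\phi$ is rational, so is $h$. Since $\phi$ has bidegree $(0,0)$, \eqref{eq:bideg} shows that $h\in I^{0,0}(H)$. Hence $h$ is a morphism of mixed Hodge modules. Conversely, any such morphism induces a Hodge morphism.

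(2) The map in the statement is well defined by the properties of $\epsilon_x$, and it is injective by Corollary~\ref{cor:hom}. Let $\phi$ be a Hodge morphism over $\R$. Put
\[
Q=P\oplus P',\qquad N=N(\sM\oplus\sM'),\qquad \sE=\bigoplus_{x\in K}\Hom(Q_x,Q).
\]
By Corollary~\ref{cor:hom} and the relation $\epsilon_x\epsilon_y=\epsilon_{xy}$, the space $\sE$ is a finite dimensional $\C$-subalgebra of $\End_\sB B(Q)$, and $\sE\otimes\C(s)=\End_\sB B(Q)$. The last algebra is semisimple, so $\sE$ is a product of matrix algebras. Let $e_{ab}$ be their matrix units. By \eqref{eq:bideg} and purity, $\sE$ acts on $N$ and preserves the total degree $p+q$.

By Lemma~\ref{lem:bridge}, we can write $\phi=\sum r_{ab}e_{ab}$ with $r_{ab}\in\C(s)$. Then $e_{aa}\phi\,e_{ba}=r_{ab}e_{aa}$. So multiplication by $r_{ab}$ preserves $e_{aa}N$ together with its total degree. The module $e_{aa}N$ is finitely generated and torsion free, and it is nonzero by Corollary~\ref{cor:span}. Hence $r_{ab}$ is integral over $\C[s]$, so it is a polynomial. Since it preserves the degree, it is a constant. This shows that
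\[
\phi=\sum_{x\in K}\hMel(h_x)\circ\epsilon_x
\]
for unique $h_x\in\Hom(P_x,P')$. The maps $\phi$ and $\epsilon_x$ are real of bidegree $(0,0)$. By uniqueness, each $h_x$ is real of type $(0,0)$. This proves the case $\Bbbk=\R$.

Suppose finally that $\phi$ is rational. Choose rational bases $\{h_{x,i}\}_i$ of the spaces $\Hom(P_x,P')$, and write
\[
\phi=\sum_{x,i}c_{x,i}\,x^s\cdot\Mel(h_{x,i})\circ\iota_x,\qquad c_{x,i}\in\R.
\]
By Corollary~\ref{cor:hom}, the maps $\Mel(h_{x,i})\circ\epsilon_x$ are linearly independent in $\Hom_{\C(s)}(D(P),D(P'))$. They remain independent over $\wh\F$, and so the same is true of the rational maps $\Mel(h_{x,i})\circ\iota_x$. Letting $\operatorname{Aut}(\C)$ act on coefficients, we find $c_{x,i}x^s\in\Q[[u]]$. Hence $c_{x,i}\in\Q$, and $x$ is a torsion point whenever $c_{x,i}\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Both Hodge modules are pure of weight $i$. In a pure Hodge module, the projector onto the sum of the negligible simple summands of the perverse sheaf is rational. It is also a central idempotent of the endomorphism algebra, so it has type $(0,0)$. Hence this sum splits off as a Hodge module, and its Mellin transform is a torsion module.

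Let $\sM$ be a non-negligible simple summand of $H^if_*\Q_X^H$, and let $\sM'$ be the complement of the negligible part of $H^if'_*\Q_{X'}^H$. The given isomorphism induces a nonzero Hodge morphism $\hMel(\sM)_\Q\to\hMel(\sM')_\Q$. By Theorem~\ref{thm3}(2), some torsion translate of $\sM$ maps nontrivially to $\sM'$, and is therefore a summand of it.
\end{proof}

\section{Hodge homotopy types}\label{sec:homotopy}

In this section we prove Theorem~\ref{thm2} and Corollary~\ref{cor1}. All cdgas are nonnegatively graded, and filtrations are multiplicative. A filtered quasi-isomorphism is a quasi-isomorphism which is also one on each $F^p$.

For a smooth closed subvariety $X\subseteq T$ of dimension $d$, we have $\wh H^d(X,\sL_X)=\varprojlim H^d(X,\sL_k)$. The Hodge filtration on each term is computed by the logarithmic de Rham complex of the canonical extension of $\sL_k|_X$ \cite[\S3]{Sa90}.

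\begin{lemma}\label{lem:homotopy}
Let $X\subseteq T$ and $X'\subseteq T'$ be smooth connected closed subvarieties of dimension $d$, such that both restriction maps on $H^1$ are injective. Suppose that an equivalence of their Hodge homotopy types over $\R$ takes $H^1(T,\R)$ onto $H^1(T',\R)$, and let $g$ be the resulting isomorphism on $H_1$. Then, after $X'$ is replaced by a translate, there is a $g$-semilinear isomorphism $\wh H^d(X,\sL_X)_\R\cong\wh H^d(X',\sL_{X'})_\R$ which identifies the Hodge filtrations.
\end{lemma}

\begin{proof}
Let $C$ be a cdga over $\Bbbk=\R$ or $\C$ with $H^0(C)=\Bbbk$. For $\xi=\sum_je_ju_j$, with $e_j\in C^1$ closed, put
\[
\mathbb H(C,\xi)=\varprojlim_kH^d\big(C[u]/(u)^k,\ \mathrm d+\xi\big),
\]
where $\mathrm d$ is the differential of $C$. Let $\alpha\colon C\to C'$ be a quasi-isomorphism, and suppose that $\alpha(\xi)-\xi'=\mathrm dh$ with $h=\sum_jh_ju_j$. Then $e^h\alpha$ is a map of twisted complexes. It is a quasi-isomorphism, as one sees on the graded pieces of the $(u)$-adic filtration.

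The element $h$ is unique up to a linear form $\ell(u)$ with coefficients in $\Bbbk$. So we obtain an isomorphism $\mathbb H(C,\xi)\cong\mathbb H(C',\xi')$ which is well defined, and compatible with composition, up to factors $e^{\ell(u)}$. The two evaluation maps of the path algebra $C'\otimes\Bbbk[z,\mathrm dz]$ are left inverses of the same quasi-isomorphism. Hence, up to such factors, the isomorphism depends only on the class of $\alpha$ in the homotopy category.

Now let $(C,F)$ be filtered quasi-isomorphic to $(E(X),F)$. Then $H^*(F^1C)\to H^*(C)$ is injective \cite{De71}. If the classes of the $e_j$ lie in $F^1H^1$, we can therefore choose all the $e_j$ and $h_j$ in $F^1$. We give $u_j$ filtration degree $-1$. A filtered quasi-isomorphism $\alpha$ then induces a filtered isomorphism on $\mathbb H$.

For $C=E(X)$, take $\xi=\sum_js_j\,dt_j/t_j$. Then $\mathbb H(C,\xi)$ is $\wh H^d(X,\sL_X)_\C$ with its Hodge filtration. For the algebra of real forms on $X$, take $\xi_\R=-\sum_ju_j\,d\arg(t_j)/2\pi$. Then $\mathbb H$ is $\wh H^d(X,\sL_X)_\R$. The comparison between the two is of the above form, since $\xi-\xi_\R$ is the differential of $\sum_js_j\log|t_j|$.

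The given equivalence thus yields a real isomorphism $\phi$ and a filtered isomorphism $\phi_F$ between the completed Alexander modules. Both are $g$-semilinear, and $\phi_F=e^{\ell}\phi$ for some complex linear form $\ell$. Write $e^\ell=y^s$, for a point $y\in T'$ and a choice of $\log y$. Then $\epsilon_y\phi=\iota_y\phi_F$ by \eqref{eq:eps}, and in the same way $\iota_{y^{-1}}\phi=\epsilon_{y^{-1}}\phi_F$. The left side of the last identity is real and its right side is filtered. So it is the required isomorphism for the translate $y^{-1}X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $T$ be the torus with character group $\sO(X)^*/\C^*$. Since $X$ is very affine, a choice of base point gives a closed embedding $X\subseteq T$. By \cite{De71}, a class in $H^1(X,\Z)\cap F^1$ is represented by a holomorphic logarithmic form $\eta$ with integral periods. It is then the class of the unit $\exp(2\pi\ii\int\eta)$. Therefore
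\[
H^1(T,\Z)=H^1(X,\Z)\cap F^1 .
\]
This subgroup is saturated, so $\pi_1(X)\to\pi_1(T)$ is onto. Define $X'\subseteq T'$ in the same way. An equivalence over $\Q$ takes $H^1(T,\Q)$ onto $H^1(T',\Q)$. If $W_1H^1(X,\Q)=0$ and we only have an equivalence over $\R$, then $F^1H^1=H^1$ for both varieties, so the tori account for all of $H^1$. In both cases, $H^1(T,\R)$ is taken onto $H^1(T',\R)$.

Let $S$ be the identity component of the stabilizer of $X$, and put $e=\dim S$ and $d=\dim X$. Choose a splitting $T=S\times T_0$. Then $X=S\times X_0$, where $X_0\subseteq T_0$ is smooth, closed and connected, has finite stabilizer, and $\pi_1(X_0)\to\pi_1(T_0)$ is onto. By the K\"unneth formula,
\begin{equation}\label{eq:kun}
\wh H^d(X,\sL_X)\cong H^e(S,\Q)\otimes\wh H^{d-e}(X_0,\sL_{X_0})=\wh H^{d-e}(X_0,\sL_{X_0})(-e),
\end{equation}
with $H_1(S)$ acting by zero. This isomorphism respects the MHS, since it is induced by the projection from $\sL_k$ to the pullback of the corresponding variation on $T_0$.

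By Theorem~\ref{thm:GL}, the right side of \eqref{eq:kun} has positive rank over the completed group ring of $\pi_1(T_0)$. Its reduction modulo $\m$ is $H^d(X,\Q)$, which is thus nonzero. Since $X$ is affine, $d$ is the top degree of its cohomology. It follows that $\dim X'=d$, and Lemma~\ref{lem:homotopy} applies.

Positivity of the rank also shows that the annihilator of \eqref{eq:kun} is exactly the ideal generated by $H_1(S)$. The same holds for $X'=S'\times X_0'$. So $g$ takes $H_1(S,\R)$ onto $H_1(S',\R)$, and in particular $S\cong S'$. By \eqref{eq:kun}, the embeddings $X_0\subseteq T_0$ and $X_0'\subseteq T_0'$ now satisfy the assumptions of Theorem~\ref{thm1}. Hence $X_0\cong X_0'$, and $X\cong X'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
(a) Given a point and a connected affine neighborhood, choose algebra generators of its coordinate ring which do not vanish at the point. Inverting them gives a very affine neighborhood, to which Theorem~\ref{thm2} applies.

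(b) The complement of an essential arrangement is very affine and has $W_1H^1=0$.

(c) We keep the notation of the previous proof. The proof of Lemma~\ref{lem:homotopy} applies to the equivalence between the algebra $H^*(X)$, with zero differential, and $X$. So after a translation, $\wh H^d(X,\sL_X)$ is identified with the cokernel of
\[
\xi\colon H^{d-1}(X)[[u]]\to H^d(X)[[u]],
\]
compatibly with the real structures and the Hodge filtrations. In this cokernel, $\bigcup_pF^p$ is the image of $H^d(X,\C)[u]$, which is stable under conjugation. By \eqref{eq:kun} and Corollary~\ref{cor:span}, we get $D(\IC_{X_0})=\ov D(\IC_{X_0})\neq0$. By Theorem~\ref{thm:rigid}, $X_0$ is a point, so $X\cong S$.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}
Let $X=\{t_1+t_2=1\}\subset(\C^*)^2$ and $P=\C_X[1]$. Integration over the interval $0<t_1<1$ identifies $V_\F(P)$ with $\F$. Then $D(P)$ is spanned by Euler's beta function $\mathrm B(s_1,s_2)$, and $\ov D(P)$ by $\mathrm B(-s_1,-s_2)$. Their ratio is
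\[
\frac{\mathrm B(s_1,s_2)}{\mathrm B(-s_1,-s_2)}=-\exp\Bigg(2\sum_{k\geq3\text{ odd}}\frac{\zeta(k)}{k}\Big((s_1+s_2)^k-s_1^k-s_2^k\Big)\Bigg).
\]
This classical function (see \cite{BD23}) illustrates the proof of Theorem~\ref{thm1}(1). The real MHS determines its Taylor series up to a rational factor. Its zeros and poles lie on the lines where $s_1$, $s_2$ or $s_1+s_2$ is a nonzero integer, and these lines determine the lattice.
\end{example}

\begin{example}
Let $X$ be the complement of $m\geq d+3$ hyperplanes in general position in $\mathbb P^d$, with $d\geq2$. These varieties depend on $d(m-d-2)$ moduli. For fixed $d$ and $m$ they are all diffeomorphic, their fundamental group is $\Z^{m-1}$, and $H^k(X)$ is of type $(k,k)$ for every $k$. So neither the MHS on cohomology nor the one on the fundamental group sees any of the moduli. By Corollary~\ref{cor1}(b), the Hodge homotopy type over $\R$ sees all of them.
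\end{example}

\begin{example}
The translations in Theorem~\ref{thm1}(2) cannot be avoided, since $\epsilon_x$ is a real Hodge isomorphism for every $x\in K$. In Theorem~\ref{thm3}(2) the weights must be equal: multiplication by $u_1$ is a nonzero Hodge morphism $\hMel(\delta_1)\to\hMel(\delta_1(-1))$, but there are no nonzero morphisms between pure Hodge modules of different weights. Finally, negligible objects must be excluded in Theorem~\ref{thm3}(1). For $T=\C^*$, the augmentation
\[
\Mel(\delta_1(-1))=A(-1)\longrightarrow\Q(-1)=\Mel(\Q^H_T[1])
\]
completes to a Hodge morphism, although there is no nonzero morphism from $\delta_1$ to $\Q_T[1]$.
\end{example}

\end{document}
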